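# Wave operators and sharp linear inviscid damping for steady Euler flows without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove linear inviscid damping with sharp rates for a general class of steady two-dimensional Euler flows that are neither parallel nor circular. The flow fills an annular domain or a wavy channel, or forms a single vortex in a simply connected domain. We assume that the period is strictly monotone across streamlines, together with a spectral condition. Under natural sign assumptions, this condition is equivalent to the absence of embedded eigenvalues. We construct an invertible wave operator conjugating the linearized Euler operator, modulo finitely many eigenmodes, to pure transport. The velocity decays exactly like $t^{-1}$. Without stagnation points, the stream function and the cross-stream velocity are $O(t^{-2})$. No vanishing at the boundary is required.

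## 1. Introduction

### Previous results

For monotone shear flows without eigenvalues, Wei, Zhang and Zhao [1] proved that the linearized velocity decays like $t^{-1}$ and its cross-stream component like $t^{-2}$; see also [2, 3]. Decay rates are also known for non-monotone shear flows [4, 5], circular flows [2] and radial vortices [6]. All these results use a continuous symmetry, which reduces the problem to ordinary differential equations.

For general steady flows satisfying an energy positivity condition, Lin and Zeng [7, Theorem 11.7] proved damping in a time-averaged sense, without a rate; see also [8]. The only quantitative result I know beyond shear and circular flows is the recent theorem of Dahne and Jia [9]. It gives optimal damping for one explicit flow, $\cos x_1+\cos x_2$ on the torus. Mixing rates for passive scalars in Hamiltonian flows are studied in [10].

This paper proves sharp rates for an open class of steady flows with no symmetry and no explicit formula, in domains with curved walls.

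### Setting

Let $D$ be a smooth bounded domain in $\mathbb R^2$ or $\mathbb T\times\mathbb R$. Let $U=\nabla^\perp\Psi$ be a steady Euler flow, with $\Psi\in C^\infty(\overline D)$ constant on each wall (component of $\partial D$). We consider two geometries.

* **Annular case:** $D$ is diffeomorphic to an annulus and $\nabla\Psi\ne0$ on $\overline D$.
* **Vortex case:** $D$ is diffeomorphic to a disc, and the only critical point of $\Psi$ in $\overline D$ is a nondegenerate interior minimum, the *centre*, with value $\Psi_c$.

The streamlines are closed, and $\Delta\Psi=F(\Psi)$ with $F$ smooth. Let $2\pi/\Omega(\Psi)$ be the period of a streamline. Throughout we assume the **twist condition**
$$\Omega'\neq0\quad\text{on }\Psi(\overline D).$$
For a shear flow this is strict monotonicity. Let $[a,b]\subset(0,\infty)$ be the range of $\Omega$.

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product. Let $V$ be the space of $H^1$ functions that vanish on one chosen wall and are constant on the other, if there is one. Its norm is $\|\varphi\|_V=\|\nabla\varphi\|$. The Biot–Savart law is $u=\nabla^\perp\psi$, $\psi=G\omega$, where $G:V^*\to V$ is defined by
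$$\langle\nabla G\omega,\nabla\varphi\rangle=-\langle\omega,\varphi\rangle\qquad(\varphi\in V).$$
With $X=U\cdot\nabla$ and $g=F'(\Psi)$, the linearized equation is
$$\partial_t\omega+L\omega=0,\qquad L=X-gXG,\qquad \omega(0)=\omega_{\rm in}.\tag{1.1}$$

Time averages of $\omega$ along streamlines are conserved. We work in the space $\mathcal H\subset L^2(D)$ where they vanish. On $\mathcal H$, the spectrum of $X$ is $i\Sigma$, where
$$\Sigma=\bigcup_{k\in\mathbb Z\setminus\{0\}}k[a,b].$$
For $\lambda\notin\Sigma$, let $T_\lambda=X(X-i\lambda)^{-1}$ on $\mathcal H$ and $T_\lambda=0$ on $\mathcal H^\perp$. Put $R_\lambda=1-GT_\lambda g$, acting on $V$. Our spectral condition is:

**(S)** For each $\lambda_0\in\Sigma$ there is $c>0$ such that $\|R_\lambda\phi\|_V\ge c\|\phi\|_V$ for all $\phi\in V$ and all nonreal $\lambda$ near $\lambda_0$.

### Results

**Theorem 1.** Assume (S). Then $L$ has finitely many eigenvalues on $\mathcal H$. They lie outside $i\Sigma$ and have finite algebraic multiplicity and smooth generalized eigenfunctions. Let $\mathcal H_c$ be the complementary spectral subspace, and let $\omega_{\rm in}\in\mathcal H_c$.

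1. The strong limits $W_\pm=\lim_{t\to\pm\infty}e^{tX}e^{-tL}$ exist on $\mathcal H_c$. They are isomorphisms onto $\mathcal H$, and $W_\pm e^{-tL}=e^{-tX}W_\pm$.
2. In both geometries, $\|u(t)\|\le C\langle t\rangle^{-1}\|\omega_{\rm in}\|_{H^2}$.
3. In the annular case,
$$\|\psi(t)\|\le C\langle t\rangle^{-2}\|\omega_{\rm in}\|_{H^3},\qquad \|u(t)\cdot\nabla\Psi\|\le C\langle t\rangle^{-2}\|\omega_{\rm in}\|_{H^4}.$$
4. If $\omega_{\rm in}\ne0$, then $\liminf_{|t|\to\infty}|t|\,\|u(t)\|>0$ and $\liminf_{|t|\to\infty}t^2\|\psi(t)\|>0$.

In the vortex case define $\beta=2F'(\Psi_c)/\Omega'(\Psi_c)$. Every radial vortex satisfying the twist condition has $\beta=8$.

**Theorem 2.**

(a) Suppose that $F'$ does not change sign and, in the vortex case, that $\beta>0$. Then (S) holds if and only if $L$ has no eigenvalue in $i\Sigma$.

(b) Condition (S) is open along smooth families of steady flows and domains. So is the condition that (S) holds and $L$ has no eigenvalue on $\mathcal H$.

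Section 7 verifies the hypotheses for several families, including flows in every planar domain with one convex hole.

If $0$ is not an eigenvalue on $\mathcal H$, the restriction to $\mathcal H$ loses nothing. Any smooth datum is then the sum of the smooth function $(L|_{\mathcal H})^{-1}L\omega_{\rm in}\in\mathcal H$ and a steady solution of (1.1).

We do not treat separatrices, so Theorem 1 does not contain [9]. We do not determine the rate for $\psi$ in the vortex case, and the Sobolev exponents are not optimized.

### Method

The guiding idea comes from Zhao [11]: remove the nonlocal term by a wave operator, obtained from a limiting absorption principle proved by compactness. Earlier wave operators in fluid mechanics appear in [4, 12, 13]. These constructions treat one Fourier mode at a time. Here all modes are coupled, and one frequency can resonate on several streamlines. We replace the explicit formulas by Kato smoothing [14].

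For the rates we use the scaling field $\Omega\partial_\Omega+\lambda\partial_\lambda$, which commutes with $T_\lambda$ in all modes simultaneously. It is related to the vector fields and conjugate operators of [3, 15, 16]. Resolvent methods in action-angle variables were used for the Vlasov–Poisson system in [17].

## 2. Coordinates and free estimates

Put $y=\Omega(\Psi)\in[a,b]$, and choose an angle $\theta\in\mathbb R/2\pi\mathbb Z$ with
$$X=y\partial_\theta,\qquad dx=m(y)\,dy\,d\theta,\qquad m=(y|\Omega'|)^{-1}.$$
In the annular case these are smooth coordinates, and we set $\rho=1$, $s=y$.

In the vortex case let $y_c\in\{a,b\}$ be the value at the centre, and set $\rho=|y-y_c|$, $s=\log\rho$. The angle can be chosen so that $z=\sqrt\rho\,e^{i\theta}$ is a smooth chart. Indeed, in polar Morse coordinates $X=\gamma\partial_\vartheta$, with $\gamma>0$ smooth. The angular mean of $1/\gamma$ is $1/y$, and we take $\theta=\vartheta+\partial_\vartheta^{-1}(y/\gamma-1)$. The operator $\partial_\vartheta^{-1}$ is a weighted integral of rotations, so it preserves smoothness. This construction depends smoothly on parameters.

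Write $f=\sum f_k(y)e^{ik\theta}$, $P_kf=f_ke^{ik\theta}$ and $f_{\ne}=f-f_0$. Let $d=(y-a)(b-y)$, so that $d\lesssim\rho$. Then
$$|\nabla f|^2\approx\rho|\partial_yf|^2+\rho^{-1}|\partial_\theta f|^2,\qquad \|\nabla f\|^2\approx\sum_k\|f_k\|_k^2,\tag{2.1}$$
where $\|v\|_k^2=\int(|\partial_sv|^2+k^2|v|^2)\,ds$. For $k\ne0$ we have $\|v\|_\infty^2\lesssim|k|^{-1}\|v\|_k^2$. Using (2.1) at the centre and Hardy's inequality at the walls gives
$$\|\sqrt\rho\,d^{-1}\varphi_{\ne}\|\lesssim\|\varphi\|_V\qquad(\varphi\in V).\tag{2.2}$$

For $\lambda\notin\Sigma$ and $f\in\mathcal H$,
$$(X-i\lambda)^{-1}f=\int_0^{2\pi}\frac{e^{i\lambda\sigma/y}}{y(1-e^{2\pi i\lambda/y})}\,f(y,\theta-\sigma)\,d\sigma,$$
where the kernel is replaced by $-\sigma/(2\pi y)$ if $\lambda=0$. This operator is bounded on every $H^r$. Since $gXG$ gains a derivative, the same holds for $(L-i\lambda)^{-1}$ when it exists. For the same reason, generalized eigenfunctions with eigenvalue outside $i\Sigma$ are smooth.

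Let $\mathcal T=\{ka,kb:k\ne0\}$. In the vortex case, call the numbers $ky_c$, $k\ne0$, *centre frequencies*.

**Lemma 3.**

(a) As a map $H^1\to V^*$, $T_\lambda$ has norm $O(\langle\lambda\rangle^{-1})$. Its $k$-th mode has norm $O(|k|^{-1})$, uniformly in $\lambda$.

(b) $T_\lambda$ extends norm-continuously, as a compact operator, to each closed half-plane $\pm\operatorname{Im}\lambda\ge0$ minus the centre frequencies. At $ky_c$ the same holds after removing mode $k$. In the annular case the extension is uniformly $\frac14$-Hölder.

(c) In the annular case, set
$$\|v\|_{*,r}=\sum_{j\le r}\|\partial_\theta^jv\|_{(H^1)^*},\qquad \ell(\lambda)=\log\big(2+\operatorname{dist}(\lambda,\mathcal T)^{-1}\big).$$
Then $\|T_\lambda f\|_{*,1}\lesssim\ell(\lambda)\|f\|_{H^1}$.

*Proof.* Mode $k$ contributes to $\langle T_\lambda f,\varphi\rangle$ the amount
$$2\pi\int_a^b\frac{p}{y-\zeta}\,dy,\qquad p=ymf_k\overline{\varphi_k},\quad\zeta=\lambda/k.$$
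Normalize $\|f_k\|_k=\|\varphi_k\|_k=1$. For $\varphi\in V$, the function $p$ vanishes at the walls, and we extend it by zero to $s\in\mathbb R$. In the variable $s$,
$$\|p\|_1\lesssim k^{-2},\qquad\|p\|_2\lesssim|k|^{-3/2},\qquad\|\partial_sp\|_2\lesssim|k|^{-1/2}.\tag{2.3}$$

In the annular case the kernel is $(s-\sigma)^{-1}$, with $\sigma=\zeta$. In the vortex case write $y-\zeta=\pm(\rho-\mu)$ and $\sigma=\log\mu$. The kernel with respect to $ds$ is then $\pm(1-e^{\sigma-s})^{-1}$. It differs from $\pm(s-\sigma)^{-1}$ by a function of $s-\sigma$ that is bounded and Lipschitz on the strip $|\operatorname{Im}|\le\pi$.

The integral $\int p\,(s-\sigma)^{-1}ds$ is a constant times the integral of $\hat p(\xi)e^{i\sigma\xi}$ over the half-line on which the exponential decays. Hence
$$\Big|\int\frac{p\,dy}{y-\zeta}\Big|\lesssim\|p\|_1+\|\hat p\|_1\lesssim\|p\|_1+\|p\|_2^{1/2}\|\partial_sp\|_2^{1/2}.\tag{2.4}$$
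By (2.3) this is $O(|k|^{-1})$. If $|k|\le|\lambda|/(2b)$, the multiplier $ky/(ky-\lambda)$ is $O(|k|/|\lambda|)$, so the contribution is $O(|\lambda|^{-1})$. This proves (a).

We also have $\||\xi|^{1/4}\hat p\|_1\lesssim1$. So each mode is uniformly $\frac14$-Hölder in $\sigma$ on either side of the real axis. The sum over modes converges uniformly by (a), and $T_\lambda:H^1\to V^*$ is compact for nonreal $\lambda$. This proves (b).

For (c), $p$ need not vanish at an endpoint $e\in\{a,b\}$, but $|p(e)|\lesssim|k|^{-1}$. Extend $p$ linearly to zero over an interval of length $|k|^{-1}$. Then (2.3) still holds, and the added piece contributes at most $C|k|^{-1}\log(2+|\lambda-ke|^{-1})$. So mode $k$ has norm $O(\ell/|k|)$. ∎

**Lemma 4.** We have
$$\Big\|\int e^{tX}Xh(t)\,dt\Big\|\lesssim\|h\|_{L^2_tH^1},\qquad \|e^{-tX}f\|_{L^2_tV^*}\lesssim\|f\|\quad(f\in\mathcal H).$$

*Proof.* Let $\tilde h(\tau)=\int e^{i\tau t}h(t)\,dt$. Mode $k$ of the integral is $iky\,\tilde h_k(ky,y)$, and
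$$\int_a^bk^2|\tilde h_k(ky,y)|^2dy\lesssim|k|\int_a^b\|\tilde h_k(ky,\cdot)\|_k^2\,dy\le\int_{\mathbb R}\|\tilde h_k(\tau,\cdot)\|_k^2\,d\tau.$$
Sum over $k$ and use Plancherel's theorem. The second bound follows by pairing the first with $X^{-1}f$. ∎

## 3. The wave operator

In Sections 3–5 we assume (S) and treat $t>0$. Negative times are handled identically in the lower half-plane.

First, $L$ has no eigenvalue in $i\Sigma$. If $L\omega=i\lambda_0\omega$ with $\lambda_0$ real, then as $\eta\downarrow0$,
$$T_{\lambda_0+i\eta}\,gG\omega=(X-i\lambda_0+\eta)^{-1}(X-i\lambda_0)\omega\to\omega\quad\text{in }L^2.$$
Thus $R_{\lambda_0+i\eta}G\omega\to0$, which for $\lambda_0\in\Sigma$ forces $\omega=0$.

The operator $gXG$ is compact and $\mathbb C\setminus\Sigma$ is connected. So the spectrum of $-iL$ outside $\Sigma$ consists of isolated eigenvalues of finite algebraic multiplicity. These are exactly the points where $R_\lambda$, a compact perturbation of the identity, is not invertible. By (S) and Lemma 3(a) they cannot accumulate at $\Sigma$ or at infinity, so there are finitely many. Outside any fixed neighbourhood of them,
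$$\|R_\lambda^{-1}\|_{V\to V}\le C,\qquad G(L-i\lambda)^{-1}=R_\lambda^{-1}G(X-i\lambda)^{-1}\qquad(\lambda\notin\Sigma).\tag{3.1}$$
Let $Q$ be the spectral projection onto $\mathcal H_c$. Then $(L-i\lambda)^{-1}Q$ is holomorphic on $\mathbb C\setminus\Sigma$.

**Existence.** Let $\omega_{\rm in}\in\mathcal H_c$. The transform
$$\hat\psi(\lambda)=\int_0^\infty e^{i\lambda t}\psi(t)\,dt=G(L-i\lambda)^{-1}\omega_{\rm in}$$
extends holomorphically to the upper half-plane. Near the eigenvalues it is bounded by $C\|\omega_{\rm in}\|$. Elsewhere (3.1) bounds it by the transform of $Ge^{-tX}\omega_{\rm in}$. Lemma 4 and the Paley–Wiener theorem give $\|\psi\|_{L^2_tV}\lesssim\|\omega_{\rm in}\|$. Now
$$e^{tX}\omega(t)=\omega_{\rm in}+\int_0^te^{t'X}X(g\psi(t'))\,dt'.$$
By Lemma 4 the right side is uniformly bounded and converges in $L^2$. So $W_+$ exists and is bounded, and the intertwining relation follows from its definition.

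Using both time directions, $\sup_{t\in\mathbb R}\|e^{-tL}Q\|<\infty$. Hence $\|\omega_{\rm in}\|\lesssim\|\omega(t)\|$ for all $t$, and $W_+$ is bounded below.

**Surjectivity.** It suffices to show that the range contains every $f=f_k(y)e^{ik\theta}$ with $k\ne0$ and $f_k\in C_c^\infty(a,b)$. Put $p=-f/(k^2|\nabla y|^2)$. Then
$$\Delta(t^{-2}e^{-ikyt}p)=e^{-ikyt}(f+t^{-1}p_1+t^{-2}p_2),$$
with $p_1,p_2$ smooth and supported in $\operatorname{supp}f$. One integration by parts gives $\|e^{-ikyt}p_1\|_{V^*}=O(t^{-1})$. Therefore
$$Ge^{-tX}f=t^{-2}e^{-ikyt}p+O_V(t^{-2}),\qquad\|XGe^{-tX}f\|=O(t^{-2}).$$
So $e^{tL}Qe^{-tX}f$ has an integrable derivative, and it converges to some $\omega_{\rm in}\in\mathcal H_c$. Also $(1-Q)e^{-tX}f\to0$, since $1-Q$ has finite rank and $e^{-tX}f\rightharpoonup0$. Thus $e^{-tL}\omega_{\rm in}-e^{-tX}f\to0$, that is, $W_+\omega_{\rm in}=f$. This proves part 1 of Theorem 1.

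**Lower bounds.** If $\omega_{\rm in}\neq0$, choose $f\in C_c^\infty(D)$ with $\langle W_+\omega_{\rm in},f\rangle\ne0$. This number is the limit of
$$\langle\omega(t),e^{-tX}f\rangle=-\langle\nabla\psi,\nabla e^{-tX}f\rangle=\langle\psi,\Delta e^{-tX}f\rangle.$$
Since $\|e^{-tX}f\|_{H^r}\lesssim\langle t\rangle^r$, part 4 follows.

## 4. Decay of the velocity

By density we may take $\omega_{\rm in}\in\mathcal H_c$ smooth, and we may assume that $t$ is large. Put
$$f=X^{-1}(1-L)\omega_{\rm in}=X^{-1}\omega_{\rm in}-\omega_{\rm in}+g(G\omega_{\rm in})_{\ne},$$
so that $\|f\|_{H^r}\lesssim\|\omega_{\rm in}\|_{H^r}$. Let $\phi(\lambda)=G(L-i\lambda)^{-1}Xf$. Then
$$\hat\psi=\frac{G\omega_{\rm in}+\phi}{1-i\lambda},\qquad\phi=GT_\lambda h,\qquad h=(g\phi+f)_{\ne}.\tag{4.1}$$

We invert the transform on the line $\lambda=\tau+i/t$, writing $\mathcal I[v]=\int_{\mathbb R}e^{-i\lambda t}v\,d\tau$. Choose $\chi_0\in C_c^\infty(\mathbb R\setminus\Sigma)$ equal to $1$ near $0$ and near the real eigenvalues of $-iL$. Set $q(\tau)=(1-\chi_0(\tau))/(1-i\lambda)$. Near $\operatorname{supp}\chi_0$, the function $\phi$ is holomorphic with values in $H^2$. Hence
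$$\psi(t)=\tfrac1{2\pi}\mathcal I[q\phi]+O_{H^2}\big(t^{-2}\|\omega_{\rm in}\|_{H^1}\big).\tag{4.2}$$

From now on $\tau\in\operatorname{supp}q$. There (3.1) holds, $|\lambda|\approx\langle\tau\rangle$, and $\|\phi\|_V\lesssim\langle\tau\rangle^{-1}\|f\|_{H^1}$. Define
$$B_\lambda(v,\varphi)=\langle\nabla v,\nabla\varphi\rangle+\langle T_\lambda gv,\varphi\rangle=\langle\nabla R_\lambda v,\nabla\varphi\rangle.$$
Then $B_\lambda(\phi,\varphi)=-\langle T_\lambda f,\varphi\rangle$, and
$$\|v\|_V\lesssim\sup_{\|\varphi\|_V=1}|B_\lambda(v,\varphi)|\qquad(v\in V).\tag{4.3}$$
We will also use
$$\|\mathcal I[T_\lambda v]\|\lesssim\|v\|_{L^2_\tau H^1}.\tag{4.4}$$
To prove it, insert $T_\lambda=\int_0^\infty e^{i\lambda\sigma}e^{-\sigma X}X\,d\sigma$, note that $e^{(t-\sigma)/t}\le e$, and apply Lemma 4 and Plancherel's theorem.

The next lemma gives a small gain at the walls and at the centre.

**Lemma 5.** There is $\varepsilon\in(0,\frac18]$ such that
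$$\|d^{-\varepsilon}\nabla\phi\|+\|d^{-\varepsilon}\nabla f\|+\|\rho^{-\varepsilon}h\|_{H^1}+\|\rho^{-1/2-\varepsilon}h\|\lesssim\|f\|_{H^2}.$$

*Proof.* The second term is controlled because $d^{-1/8}\in L^6(D)$ and $H^1\subset L^3$. The last two terms are controlled by the first two, by (2.1).

For the first, let $w=(d+\kappa)^{-\varepsilon}$ with $\kappa>0$. Define $M:V\to V$ by
$$M\varphi=w\varphi_{\ne}+\int_{y_0}^yw\,\varphi_0'\,dy,$$
where $y=y_0$ is the wall on which elements of $V$ vanish. Then
$$\nabla M\varphi=w\nabla\varphi+\varphi_{\ne}\nabla w,\qquad|\nabla w|\le C\varepsilon w\sqrt\rho/d.$$
By (2.2), $\|\phi_{\ne}\nabla w\|\le C\varepsilon\|M\phi\|_V$, so $\|w\nabla\phi\|\lesssim\|M\phi\|_V$. Since $w$ commutes with $T_\lambda g$,
$$B_\lambda(M\phi,\varphi)=-\langle T_\lambda f,w\varphi_{\ne}\rangle+\langle\phi_{\ne}\nabla w,\nabla\varphi\rangle-\langle\nabla\phi,\varphi_{\ne}\nabla w\rangle.$$
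By (2.2) again, the last two terms are at most $C\varepsilon\|M\phi\|_V\|\varphi\|_V$.

The first term is at most $C\|f\|_{H^2}\|\varphi\|_V$. To see this, split $f$ by a cutoff in $y$. For the part near the centre, use Lemma 3(a) and $\|wf\|_{H^1}\lesssim\|w\nabla f\|$, which follows from (2.1) since $f_0=0$. For the part away from the centre, apply the first inequality of (2.4) to $p=wymf_k\overline{\varphi_k}$. The Hausdorff–Young, Hölder and Hardy inequalities give
$$\|p\|_1+\|\hat p\|_1\lesssim\|p\|_{W^{1,3/2}}\lesssim\|w\|_{L^6}\|f_k\|_k\|\varphi_k\|_k.$$

All constants are independent of $\kappa$ and of $\varepsilon\le\frac18$. Apply (4.3), fix $\varepsilon$ small enough to absorb the error, and let $\kappa\to0$. ∎

Let $A=y\partial_y$. The multiplier $ky/(ky-\lambda)$ is homogeneous of degree zero in $(y,\lambda)$. Hence
$$[A+\lambda\partial_\lambda,\,T_\lambda]=0.\tag{4.5}$$
The field $A$ is singular at the centre and transverse to the walls, so we cut it off. Fix a smooth $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For small $\delta>0$ let $Z=\chi(d/\delta)A$. This smooth field is supported in $\{d\ge\delta\}$, its divergence depends only on $y$, and
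$$|Z|\lesssim\rho^{-1/2},\qquad|DZ|\lesssim d^{-1},\qquad|\nabla\operatorname{div}Z|\lesssim\sqrt\rho\,d^{-2}.\tag{4.6}$$

**Lemma 6.** Suppose that $|y-\lambda/k|\ge\delta$ for all $k\ne0$ whenever $d(y)\le2\delta$. Then
$$\|(Z+\lambda\partial_\lambda)\phi\|_V\lesssim\delta^{\varepsilon-1}\|f\|_{H^2}.$$

*Proof.* Normalize $\|f\|_{H^2}=1$, and let $\varphi\in V$ be smooth with $\|\varphi\|_V=1$. The function $v=(Z+\lambda\partial_\lambda)\phi$ lies in $V$. Differentiating (4.1) gives
$$B_\lambda(v,\varphi)=\mathcal E-\langle T_\lambda((Zg)\phi_{\ne}+Zf),\varphi\rangle-\langle T'h,\varphi\rangle.$$
Here $\mathcal E=\langle\nabla Z\phi,\nabla\varphi\rangle+\langle Z\Delta\phi,\varphi\rangle$, and $T'$ has multiplier $(1-\chi(d/\delta))\,y\zeta/(y-\zeta)^2$, with $\zeta=\lambda/k$.

Integrating by parts, and using $\Delta\phi\in\mathcal H$,
$$\mathcal E=\int(DZ+DZ^T-\operatorname{div}Z)\nabla\phi\cdot\nabla\overline\varphi\,dx+\langle\nabla\phi,\nabla(\varphi_{\ne}\operatorname{div}Z)\rangle.$$
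By (4.6), (2.2) and Lemma 5,
$$|\mathcal E|\lesssim\|\mathbf 1_{d\ge\delta}\,d^{-1}\nabla\phi\|\lesssim\delta^{\varepsilon-1}.$$

Next, $|Zg|\lesssim1$ and $|\nabla(Zg)|\lesssim\sqrt\rho/d$, so $\|(Zg)\phi_{\ne}\|_{H^1}\lesssim1$. By (4.6) and Lemma 5, $\|Zf\|_{H^1}\lesssim\delta^{\varepsilon-1}$. Lemma 3(a) then bounds the second term.

Finally, the multiplier of $T'$ is $O(\delta^{-2})$ and is supported in $\{d\le2\delta\}$. On the component of this set at the centre, the $L^2$ norms of $h$ and $\varphi_{\ne}$ are $O(\delta^{1/2+\varepsilon})$ and $O(\delta^{1/2})$. On a component at a wall they are $O(\delta^{1/2})$ and $O(\delta)$, by the trace and Hardy inequalities. So the last term is $O(\delta^{\varepsilon-1})$, and (4.3) finishes the proof. ∎

**Proof of Theorem 1, part 2.** Normalize $\|f\|_{H^2}=1$. Take a Whitney partition of $\mathbb R\setminus\mathcal T$ into intervals $I_j$ of length $l_j\approx\operatorname{dist}(I_j,\mathcal T)$, and pick $\tau_j\in I_j$. The set $\mathcal T$ has bounded gaps and boundedly many points in each unit interval. Hence
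$$\sum_jl_j^\varepsilon\langle\tau_j\rangle^{-1-\varepsilon}<\infty.\tag{4.7}$$

For $\tau\in I_j$, $e\in\{a,b\}$ and $k\ne0$, we have $|e-\lambda/k|\gtrsim l_j/\langle\tau_j\rangle$. This follows by considering $|k|\le2\langle\tau\rangle/a$ and $|k|>2\langle\tau\rangle/a$ separately. So Lemma 6 applies on $I_j$ with $\delta_j=c\,l_j/\langle\tau_j\rangle$, for a small fixed $c$. Let $Z_j$ be the corresponding field.

Integration by parts in $\tau$ gives
$$it\,\mathcal I[q\phi]=\mathcal I[q'\phi]+\sum_j\Big(\mathcal I\big[\mathbf 1_{I_j}q\lambda^{-1}(Z_j+\lambda\partial_\lambda)\phi\big]-Z_j\Phi_j\Big),$$
where $\Phi_j=\mathcal I[\mathbf 1_{I_j}q\lambda^{-1}\phi]$. The term $\mathcal I[q'\phi]$ is bounded in $V$. By Lemma 6, the first term of the $j$-th summand has $V$ norm at most
$$C\,l_j\langle\tau_j\rangle^{-2}\delta_j^{\varepsilon-1}\approx l_j^\varepsilon\langle\tau_j\rangle^{-1-\varepsilon}.$$

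For the second, apply the div–curl identity to the compactly supported field $|Z_j|\nabla\Phi_j$. With (4.6) this gives
$$\|Z_j\Phi_j\|_V\lesssim\||Z_j|\Delta\Phi_j\|+\||DZ_j|\nabla\Phi_j\|\lesssim\delta_j^{\varepsilon-1/2}\|\rho^{-\varepsilon}\Delta\Phi_j\|+\delta_j^{\varepsilon-1}\|d^{-\varepsilon}\nabla\Phi_j\|.$$
Since $\rho^{-\varepsilon}\Delta\phi=T_\lambda(\rho^{-\varepsilon}h)$, (4.4) and Lemma 5 give
$$\|\rho^{-\varepsilon}\Delta\Phi_j\|\lesssim l_j^{1/2}\langle\tau_j\rangle^{-2},\qquad\|d^{-\varepsilon}\nabla\Phi_j\|\lesssim l_j\langle\tau_j\rangle^{-2}.$$
So $\|Z_j\Phi_j\|_V\lesssim l_j^\varepsilon\langle\tau_j\rangle^{-1-\varepsilon}$ as well. By (4.7), $\|\mathcal I[q\phi]\|_V\lesssim t^{-1}$, and (4.2) gives the result. ∎

## 5. The rate $t^{-2}$ in the annular case

Here $A$ is smooth, and we use it without a cutoff. Let $C_1=[A,G]$ and $C_2=[A,C_1]$.

**Lemma 7.** There is a bounded operator $K:H^{1/2}(\partial D)\to H^1(D)$ such that, for smooth $v\in\mathcal H$,
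$$\|\partial_\theta Gv\|_{H^1}+\|C_1v\|_{H^1}\lesssim\|v\|_{*,1},\qquad\|C_2v-K(v|_{\partial D})\|_{H^1}\lesssim\|v\|_{*,2}.$$

*Proof.* Let $G_0$ be the Dirichlet inverse of $\Delta$, let $E$ be harmonic extension, and let $N=\partial_nG_0$. For every second-order operator $P$ with smooth coefficients,
$$\sum_{j\le r}\|\partial_\theta^jG_0v\|_{H^1}+\|Nv\|_{H^{r-1/2}(\partial D)}+\|PG_0v\|_{*,r}\lesssim\|v\|_{*,r}.\tag{5.1}$$
For $r=0$, the three bounds follow in turn from the energy estimate, Green's formula, and one integration by parts. The last uses $\nabla G_0v=(Nv)n$ on $\partial D$. The general case follows by induction from
$$\partial_\theta G_0v=G_0\big(\partial_\theta v+[\Delta,\partial_\theta]G_0v\big).$$

Now take $P=[\Delta,A]$ and $\alpha=A\cdot n$. Comparing Laplacians and boundary values gives
$$C_0:=[A,G_0]=G_0PG_0+E\alpha N.$$
By (5.1), $\|C_0v\|_{H^1}\lesssim\|v\|_{*,1}$. Commuting again,
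$$[A,C_0]=C_0PG_0+G_0[A,P]G_0+G_0PC_0+AE\alpha N-E\alpha NA.$$
By (5.1), the first four terms applied to $v$ are bounded in $H^1$ by $C\|v\|_{*,2}$. For the fifth, write
$$NAv=\partial_nAG_0v-NPG_0v-\partial_nE\alpha Nv.$$
Because $G_0v$ vanishes on $\partial D$ and has Laplacian $v$, the function $\partial_nAG_0v-\alpha v$ on $\partial D$ is a first-order tangential operator applied to $Nv$. So (5.1) gives
$$\|NAv-\alpha v\|_{H^{1/2}(\partial D)}\lesssim\|v\|_{*,2}.$$
This proves the lemma for $G_0$, with $K=-E\alpha^2$.

It remains to treat $G-G_0$. Let $\mathsf e\in V$ be harmonic and equal to $1$ on the second wall. For $v\in\mathcal H$,
$$(G-G_0)v=-\|\mathsf e\|_V^{-2}\langle v,\mathsf e_{\ne}\rangle\,\mathsf e.$$
Commute with $A$ and integrate by parts. The first commutator has no boundary term, since $\mathsf e_{\ne}=0$ on $\partial D$. The second has a boundary term linear in $v|_{\partial D}$, which we add to $K$. All other terms have finite rank and smooth kernels. ∎

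**The stream function.** Normalize $\|f\|_{H^3}=1$, and put $S=A+\lambda\partial_\lambda$. On $H^1$, the operator
$$J_\lambda=(1-GT_\lambda g)^{-1}=1+R_\lambda^{-1}GT_\lambda g$$
is uniformly bounded and uniformly $\frac14$-Hölder for $\tau\in\operatorname{supp}q$, by (3.1) and Lemma 3. Applying $S$ to (4.1) and using (4.5) gives
$$S\phi=J_\lambda\big[GT_\lambda((Ag)\phi+Af)+C_1T_\lambda h\big],$$
$$S^2\phi=J_\lambda\big[GT_\lambda(2(Ag)S\phi+(A^2g)\phi+A^2f)+2C_1T_\lambda Sh+C_2T_\lambda h\big].$$

Lemmas 3 and 7 give $\|S\phi\|_{H^1}+\|\partial_\theta\phi\|_{H^1}\lesssim\ell$. Lemma 3(c) then gives $\|T_\lambda Sh\|_{*,1}+\|T_\lambda h\|_{*,2}\lesssim\ell^2$. Since $h=f$ on $\partial D$,
$$S^2\phi=J_\lambda K(T_\lambda f|_{\partial D})+O_{H^1}(\ell^2).\tag{5.2}$$

We have $-t^2\mathcal I[q\phi]=\mathcal I[\partial_\tau^2(q\phi)]$, and
$$\lambda\partial_\lambda\phi=S\phi-A\phi,\qquad\lambda^2\partial_\lambda^2\phi=S^2\phi-2AS\phi+A^2\phi-S\phi+A\phi.$$
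The integral $\int\langle\tau\rangle^{-2}\ell^2\,d\tau$ is bounded uniformly in $t$. So all the resulting terms are bounded in $L^2$, except possibly
$$A^2\mathcal I[q\lambda^{-2}\phi]\qquad\text{and}\qquad\mathcal I\big[q\lambda^{-2}J_\lambda K(T_\lambda f|_{\partial D})\big].$$
The first equals $A^2G\,\mathcal I[T_\lambda(q\lambda^{-2}h)]$. It is bounded by (4.4) and elliptic regularity.

For the second, on the wall $y=e$ we have
$$T_\lambda f=\sum_{k\ne0}\frac{ke}{ke-\lambda}f_k(e)e^{ik\theta}.$$
The terms with $|\tau-ke|\ge1$ together have $H^{1/2}$ norm $O(\langle\tau\rangle)$. This is integrable against $|q\lambda^{-2}|\lesssim\langle\tau\rangle^{-3}$. Each remaining term has the form
$$ke\int_{|\tau-ke|<1}e^{-i\lambda t}\frac{\Theta(\tau)}{ke-\lambda}\,d\tau,\qquad\|\Theta\|_{C^{1/4}_\tau H^1}\lesssim|k|^{-3}.$$
Subtracting $\Theta(ke)$ leaves an absolutely convergent integral, bounded uniformly in $t$. The subtracted part is controlled by
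$$\sup_{t\geq1}\Big|\int_{-1}^1\frac{e^{-i\sigma t}}{\sigma+i/t}\,d\sigma\Big|<\infty.$$
So each such term is $O(k^{-2})$, and the sum converges. By (4.2), $\|\psi(t)\|\lesssim t^{-2}\|\omega_{\rm in}\|_{H^3}$.

**The cross-stream velocity.** Applying this bound to the datum $L\omega_{\rm in}$ gives $\|\partial_t\psi\|\lesssim t^{-2}\|\omega_{\rm in}\|_{H^4}$. Since $u\cdot\nabla\Psi=-X\psi$, it suffices to prove
$$\|X\psi\|\lesssim\|\psi\|+\|\partial_t\psi\|.\tag{5.3}$$

Write $\psi=\psi^D+c(t)\mathsf e$, with $\psi^D=G_0\omega$. Choose a smooth $v=v(y)$ that vanishes on both walls and has $\oint\partial_nv=1$ on the second wall. Green's formula gives $0=\langle\omega,v\rangle=\langle\psi,\Delta v\rangle-c$. Thus $|c|\lesssim\|\psi\|$ and $|c'|\lesssim\|\partial_t\psi\|$.

The function $(\partial_t+X)\psi^D$ vanishes on $\partial D$. By (1.1), its Laplacian is $[\Delta,X]\psi^D+gX\psi$. Test against $\varphi\in H^2\cap H^1_0$ and move all derivatives onto $\varphi$. No boundary terms arise, because $\psi^D$ and $\varphi$ vanish on $\partial D$ and $X$ is tangent to it. By duality, $\|(\partial_t+X)\psi^D\|\lesssim\|\psi\|$. This proves (5.3) and completes the proof of Theorem 1. ∎

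## 6. Proof of Theorem 2

### Part (a)

Section 3 showed that (S) excludes eigenvalues in $i\Sigma$. Conversely, suppose (S) fails. Then there are $\lambda_n\to\lambda_0\in\Sigma$, say in the upper half-plane, and $\phi_n\rightharpoonup\phi$ in $V$, with
$$\|\phi_n\|_V=1,\qquad R_{\lambda_n}\phi_n\to0.$$

Let $T=T_{\lambda_0+i0}$. If $\lambda_0=ky_c$ is a centre frequency, define mode $k$ of $T$ as multiplication by $y/(y-y_c)$. This is bounded from $H^1$ to $V^*$ by (2.1). In all cases Lemma 3 gives
$$\phi=GTg\phi.\tag{6.1}$$
At a centre frequency, one first tests against the dense set of functions whose $k$-th mode vanishes near the centre.

We show that $\phi\ne0$ and that $Tg\phi$ is an $L^2$ eigenfunction.

**Step 1: $\phi\ne0$.** Away from centre frequencies this follows from norm continuity and compactness. So let $\lambda_0=ky_c$, and suppose $\phi=0$. In the chart $z$,
$$B_{\lambda_n}(v,\varphi)=\int\mathsf a\nabla v\cdot\nabla\overline\varphi\,dz+\int\frac{2F'/\Omega'}{|z|^2-\mu_n}P_kv\,\overline{P_k\varphi}\,dz+(\text{other modes}),$$
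where $\mu_n\to0$ is nonreal. The matrix $\mathsf a$ is smooth and positive, and $\det\mathsf a=1$ because the dimension is two.

For $v=\phi_n$, three simplifications cost only $o(1)\|\varphi\|_V$:

* The other modes can be dropped, by Lemma 3(b).
* The coefficient $2F'/\Omega'=\beta+O(\rho)$ can be replaced by $\beta$. This follows from (2.4), since $\phi_n\to0$ in $L^2(D)$.
* The matrix $\mathsf a$ can be replaced by $\mathsf a_0=\mathsf a(0)$. Indeed, testing with cutoffs of $\phi_n$ shows that $\nabla\phi_n\to0$ in $L^2$ outside each neighbourhood of the centre.

Extend $\phi_n$ by zero. For all $\varphi\in\dot H^1(\mathbb R^2)$ we then have
$$\int\mathsf a_0\nabla\phi_n\cdot\nabla\overline\varphi\,dz+\int\frac{\beta}{|z|^2-\mu_n}P_k\phi_n\,\overline{P_k\varphi}\,dz=o(1)\|\nabla\varphi\|.\tag{6.2}$$
To pass to such $\varphi$, subtract its mean over the disc and split it with a radial cutoff.

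Let $\Pi$ be the Fourier multiplier with symbol $|\xi|^2/(\mathsf a_0\xi\cdot\xi)$. The angular mean of this symbol is $(\det\mathsf a_0)^{-1/2}=1$. Since the Fourier transform commutes with $P_k$,
$$P_k\Pi P_k=P_k.\tag{6.3}$$
This identity removes the eccentricity of the vortex core. Test (6.2) with $\varphi=\Pi P_k\tilde\varphi$, and use the variable $s=\log(|z|^2/|\mu_n|)$. The $k$-th coefficient $v_n$ of $\phi_n$ then satisfies $O_{\nu_n}v_n\to0$ in $H^{-1}(\mathbb R)$, where
$$O_\nu=-4\partial_s^2+k^2+\frac{\beta e^s}{e^s-\nu},\qquad\nu_n=\frac{\mu_n}{|\mu_n|}.$$

By the proof of Lemma 3, a subsequence of $O_{\nu_n}$ converges in norm to some $O_\nu:H^1\to H^{-1}$, possibly with $\nu=1\pm i0$. This limit is a compact perturbation of the coercive operator $-4\partial_s^2+k^2+\beta\mathbf 1_{s>0}$. It is also injective. Indeed, let $O_\nu v=0$.

* If $\nu$ is nonreal, the imaginary part of $\langle O_\nu v,v\rangle$ gives $v=0$.
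* If $\nu=-1$, positivity gives $v=0$.
* If $\nu=1\pm i0$, the imaginary part gives $v(0)=0$, so $v\in H^2$ by Hardy's inequality. Testing with $v\mathbf 1_{s>0}$ gives $v=0$ for $s\ge0$, hence $v'(0)=0$. For small $s<0$ we have $|v''(s)|\lesssim\sup_{[s,0]}|v'|$. This forces $v=0$ near $0$, and then everywhere.

So $O_\nu$ is invertible, and $v_n\to0$ in $H^1$. Now (6.2) and (2.4) give $\|\phi_n\|_V\to0$, a contradiction.

**Step 2: resonances away from the centre.** Take the imaginary part of $\|\phi\|_V^2+\langle Tg\phi,\phi\rangle=0$. Plemelj's formula gives
$$\sum_{j:\ \lambda_0/j\in(a,b)}\operatorname{sgn}(j)\,\big(ymg|\phi_j|^2\big)(\lambda_0/j)=0.$$
All these $j$ have the sign of $\lambda_0$, and $g$ has one sign. So $g\phi_j$ vanishes at each interior resonance. It also vanishes at the walls. By Hardy's inequality $Tg\phi\in L^2$, except possibly for mode $k$ when $\lambda_0=ky_c$.

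**Step 3: the resonance at the centre.** Let $\lambda_0=ky_c$. By Step 2,
$$\operatorname{div}(\mathsf a\nabla\phi)-\beta|z|^{-2}P_k\phi=:\mathsf r\in L^2.$$
Put $Y=\beta/(|z|^2+\kappa)$. We claim that, uniformly in $\kappa>0$,
$$\|YP_kv\|+\|\nabla^2v\|\lesssim\|\operatorname{div}(\mathsf a_0\nabla v)-YP_kv\|\qquad(v\in H^2(\mathbb R^2)).\tag{6.4}$$

Call the function on the right $\mathsf r_0$, and let $\tilde v=P_kv$. By (6.3), $\Delta\tilde v-Y\tilde v=P_k\Pi\mathsf r_0$. Since $|\nabla\sqrt Y|\le\sqrt Y/|z|$ and $|k|\ge1$,
$$\operatorname{Re}\langle\nabla\tilde v,\nabla(Y\tilde v)\rangle=\|\nabla(\sqrt Y\tilde v)\|^2-\|\tilde v\nabla\sqrt Y\|^2\ge0.$$
Pairing the equation with $Y\tilde v$ therefore gives $\|Y\tilde v\|\lesssim\|\mathsf r_0\|$, and (6.4) follows.

Let $\phi^\kappa\in V\cap H^2$ solve $\operatorname{div}(\mathsf a\nabla\phi^\kappa)-YP_k\phi^\kappa=\mathsf r$. These problems and their limit are uniformly coercive, so $\phi^\kappa\rightharpoonup\phi$ in $V$ as $\kappa\to0$. Apply (6.4) to $\phi^\kappa$ times a radial cutoff. Choose its support small enough that the term $(\mathsf a-\mathsf a_0):\nabla^2$ is absorbed. This bounds $\|YP_k\phi^\kappa\|$ uniformly, so $|z|^{-2}P_k\phi\in L^2$.

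In all cases, therefore, $\omega=Tg\phi\in\mathcal H$. By (6.1), $G\omega=\phi\ne0$ and $(X-i\lambda_0)\omega=gX\phi$. Thus $L\omega=i\lambda_0\omega$. ∎

### Part (b)

The geometric hypotheses are open. Identify the domains of the family through the coordinates $(\xi,\theta)$, where $\xi=(y-a)/(b-a)$. Then $V$ is fixed, the Dirichlet form is norm-continuous in the parameter, and Lemma 3 holds uniformly. Mode $k$ of $\langle T_\lambda g\phi,\varphi\rangle$ is
$$2\pi\int_0^1\frac{F'}{|\Omega'|}\,\frac{\phi_k\overline{\varphi_k}}{\xi-\xi_k}\,d\xi,\qquad\xi_k=\frac{\lambda/k-a}{b-a},$$
and the coefficient $F'/|\Omega'|$ varies continuously in $C^1$.

Suppose (S) fails for a sequence of flows in the family converging to one that satisfies (S). Then there are nonreal $\lambda_n$, at distance $o(1)$ from the corresponding sets $\Sigma$, at which the lower bounds of the operators $R^{(n)}_{\lambda_n}$ tend to zero. By Lemma 3(a) they are bounded. We may assume that they converge from one side to some $\lambda_0\in\Sigma$.

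If $\lambda_0$ is not a centre frequency, put $\lambda_n'=\lambda_n$. If $\lambda_0=ky_c$, choose $\lambda_n'$ so that $\xi_k$ for the limit flow at $\lambda_n'$ equals $\xi_k$ for the $n$-th flow at $\lambda_n$. In either case $\lambda_n'\to\lambda_0$ from the same side. Lemma 3 and (2.4) give $B^{(n)}_{\lambda_n}-B_{\lambda_n'}\to0$ in norm. This contradicts (S) for the limit flow.

For the second assertion, apply the same argument with $\lambda_n$ at or near eigenvalues of the $n$-th flow, allowing any limit $\lambda_0\in\mathbb C$. ∎

## 7. Examples

If $F'\equiv0$, then $R_\lambda=1$, so (S) holds and there are no eigenvalues. The first two examples combine this with Theorem 2(b).

**Any planar domain with one convex hole.** Let $\Psi^0$ be harmonic, equal to $0$ on the inner wall and $1$ on the outer wall. Let $\Gamma(\sigma+i\vartheta)$ map a flat cylinder conformally onto $D$, with $\sigma=0$ at the inner wall. Then $\Psi^0$ is proportional to $\sigma$, and the period is proportional to $\int|\Gamma'|^2d\vartheta$.

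This integral is convex in $\sigma$, by subharmonicity. Its derivative at $\sigma=0$ is $2\int\varkappa|\Gamma'|^3d\vartheta>0$, where $\varkappa$ is the curvature of the hole. So the twist condition holds. For any smooth $F_1$ and small $\epsilon$, the implicit function theorem gives a solution of $\Delta\Psi=\epsilon F_1(\Psi)$ with the same boundary values. Theorem 1 applies to it, with $\mathcal H_c=\mathcal H$.

**Non-circular vortices.** Let $\Psi^0=\frac12r^2+\frac13r^3\cos3\vartheta$, so that $\Delta\Psi^0=2$. Let $D$ be the bounded component of $\{\Psi^0<E_0\}$, where $0<E_0<\frac16$. By Lagrange inversion, the area inside the level $E<\frac16$ is
$$\sum_{n\ge1}\frac{(2E)^n}{2n}\binom{3n-3}{2n-2}\int_0^{2\pi}\big(\tfrac23\cos3\vartheta\big)^{2n-2}d\vartheta.$$
The period is the derivative of this area. All coefficients are positive, so the twist condition holds. Theorem 1 therefore applies, with $\mathcal H_c=\mathcal H$, to the nearby solutions of $\Delta\Psi=2+\epsilon F_1(\Psi)$ on small smooth deformations of $D$.

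The next two examples need no smallness of $F'$.

**Wavy channels.** Take a shear flow on $\mathbb T\times[0,1]$ whose profile satisfies $v>0$, $v'\ne0$ and $v''>0$. Then $F'=v''/v>0$. Rayleigh's criterion excludes nonreal phase speeds. For a real phase speed $c$, an eigenfunction $\psi_k$ vanishes where $v=c$, and integration by parts gives
$$\int\Big(\Big|\psi_k'-\frac{v'\psi_k}{v-c}\Big|^2+k^2|\psi_k|^2\Big)dx_2=0.$$
So there are no eigenvalues, and (S) holds by Theorem 2(a). Since $\Delta-F'$ is invertible, the flow continues to channels with slightly deformed walls. Theorem 1 applies there, with $\mathcal H_c=\mathcal H$.

**Elliptical vortices.** If a vortex is invariant under $x\mapsto-x$, this map acts as $\theta\mapsto\theta+\pi$. All the proofs then restrict to even perturbations, which contain only even $k$.

Take $\Psi=-J_0(jr)$ in the unit disc, where $j$ is the first zero of $J_0$. It has $F'=-j^2$ and $\beta=8$. The twist condition holds because $r^{-1}\partial_r\Omega=-j^2J_2(jr)/r^2<0$ on $[0,1]$. Nonreal phase speeds are excluded as above. For real $c$, put $p=r(\Omega-c)$. An eigenfunction then satisfies
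$$\int_0^1\Big(\Big|\psi_k'-\frac{p'}p\psi_k\Big|^2+\frac{k^2-1}{r^2}|\psi_k|^2\Big)r\,dr=0,$$
so there is none with $|k|\ge2$. By Theorem 2, the conclusions of Theorem 1 hold for all even perturbations in $\mathcal H$ of the flow given by the first Dirichlet eigenfunction of an ellipse of small eccentricity.
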